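\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\title{Limit laws for maximum flows on a lattice\\ in dimension four and higher
\footnotetext{AMS classification: 60K35, 60G70, 82B44.}
\footnotetext{Key words and phrases: maximum flow, minimum cut, Gumbel law, central limit theorem, first passage percolation.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Each edge of $\ZZ^d$ carries an independent capacity with distribution $F$. We find the limit law of the maximum flow from the bottom to the top of a box with side $n$ and height $m$. Up to a sign it is the Gumbel law, on the scale $(n^{d-1}/\log m)^{1/2}$, and all moments converge. When the cutset is pinned to the sides of the box, the limit is Gaussian. These results hold for every non-degenerate $F$ with an exponential moment once $d$ is large. They also hold for every $d\geq4$ when the capacities are bounded and close to a constant in mean. Atoms and zero capacities are allowed, so the number of edge-disjoint open crossings in Bernoulli percolation is included.
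\end{abstract}

\section{Introduction of the model and results.}

Give the nearest-neighbor edges of $\ZZ^d$ independent capacities $\tau(e)\geq0$ with a common distribution $F$ that is not a point mass. We assume an exponential moment, and choose the unit of capacity and a number $b$ so that
\[
\EE\tau(e)=1,\qquad \EE\exp(\tau(e)/b)\leq2. \tag{1.1}
\]
A {\em flow} sends through each edge an amount no larger than its capacity, and is conserved at the vertices outside a given source and sink. A {\em cutset} is a set of edges that meets every path from the source to the sink. By the max-flow min-cut theorem, the maximum flow equals the least total capacity of a cutset. A cutset is {\em optimal} if it attains this value and no proper subset of it is a cutset.

Let $\Lambda=\{1,\dots,n\}^{d-1}$. We denote by $\phi(n,m)$ the maximum flow in the box $\Lambda\times\{0,\dots,m\}$ from its bottom face to its top face. We also consider the {\em pinned} flow $\psi(n)$. Let $\partial\Lambda$ be the set of points of $\Lambda$ with a coordinate equal to $1$ or $n$. Then $\psi(n)$ is the infimum of the capacities of the finite cutsets in $\Lambda\times\ZZ$ between $\partial\Lambda\times(-\infty,0]$ and $\partial\Lambda\times[1,\infty)$.

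The first order behavior is known. After the work of Grimmett and Kesten (1984) for $d=2$ and of Kesten (1987) for $d=3$, Zhang (2018) proved in all dimensions that there is a {\em flow constant} $\nu$ with
\[
\phi(n,m)/n^{d-1}\to\nu\quad\text{when } n,m\to\infty \text{ and } \log m=o(n^{d-1}). \tag{1.2}
\]
Rossignol and Th\'eret (2010) weakened the moment assumption. In his Remark 4, Zhang pointed to the asymptotics of the variance as a much harder problem. For capacities with two positive values and $m\geq Cn$, Dembin and Garban (2023) showed that
\[
c\,n^{d-1}/m\leq\Var\phi(n,m)\leq C\,n^{d-1}/\log n, \tag{1.3}
\]
the lower bound under a further condition on $F$. Bassan, Gilboa and Peled (2023) proved that the pinned cutset is localized and has decaying correlations when $d\geq4$ and $F$ is sufficiently concentrated relative to $d$. They assume that $F$ has no atoms and that its support is bounded away from zero. We know of no earlier limit law for $\phi(n,n)$.

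In this paper, we obtain the limit laws of both flows under either of the following conditions.

\medskip
\noindent(A) $d\geq4$, $\tau(e)\leq b$ a.s., and $\EE|\tau(e)-1|\leq\epsilon_0$, where $\epsilon_0=\epsilon_0(b,d)>0$.

\noindent(B) $d\geq d_0$ and $b\leq d^{1/5}$, where $d_0$ is an absolute constant.
\medskip

The constants $\epsilon_0$ and $d_0$ are fixed in the proof. Every $F$ with an exponential moment satisfies (B) in all large dimensions. Our first theorem is geometric.

\medskip
{\bf Theorem 1.} {\em Under (A) or (B), for large $n$ and all $h\geq1$, the probability that an optimal cutset for $\psi(n)$ leaves $\Lambda\times[-h,h]$ is at most $Cn^{d-1}\exp(-ch^{1/(4d)})$.}
\medskip

The letters $C$ and $c$ stand for positive constants that depend only on $F$ and $d$, and $L$ stands for an absolute constant. Their values may differ between occurrences. The pinned flow has Gaussian fluctuations.

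\medskip
{\bf Theorem 2.} {\em Under (A) or (B), there are a constant $\sigma=\sigma(F,d)>0$ and a polynomial $\tilde\mu$ with leading term $\nu n^{d-1}$ such that
\[
\EE\psi(n)=\tilde\mu(n)+O(e^{-cn^{1/4}}),\qquad \Var\psi(n)=\sigma^2n^{d-1}+O(n^{d-2}),
\]
and $(\psi(n)-\tilde\mu(n))/(\sigma n^{(d-1)/2})$ converges in distribution to a standard normal variable.}
\medskip

Our main result concerns the flow in (1.2). We let $n\to\infty$ and $m=m(n)$ with
\[
\log m/\log\log n\to\infty,\qquad \log m\leq n^{1/200}. \tag{1.4}
\]
This includes cubes, and every height that is a power of $n$. Put
\[
z_m=\sqrt{2\log m}-\frac{\log\log m+\log4\pi}{2\sqrt{2\log m}}.
\]

{\bf Theorem 3.} {\em Assume (A) or (B), and let $\sigma$ be as in Theorem 2. There is a polynomial $\mu$ with leading term $\nu n^{d-1}$ such that, under (1.4), the variable $Z$ defined by
\[
\phi(n,m)=\mu(n)-\sigma n^{(d-1)/2}\Big(z_m+\frac{Z}{\sqrt{2\log m}}\Big) \tag{1.5}
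\]
satisfies $\PP[Z\leq u]\to\exp(-e^{-u})$ for all real $u$, with convergence of all moments. In particular,
\[
\Var\phi(n,m)\sim\frac{\pi^2\sigma^2}{12}\,\frac{n^{d-1}}{\log m}. \tag{1.6}
\]
With probability tending to one, each optimal cutset lies in a horizontal slab of height $(\log mn)^{9d}$.}
\medskip

{\bf Remark 1.} In Bernoulli bond percolation with parameter $p$, the maximum flow counts edge-disjoint open crossings. After the normalization (1.1), condition (A) holds for $d\geq4$ and $p<1$ close to $1$. Condition (B) holds for $d\geq d_0$ and $2d^{-1/5}\leq p<1$.
\medskip

{\bf Remark 2.} The logarithm in (1.3) is the analogue of the one found by Benjamini, Kalai and Schramm (2003) for passage times. For passage times in rotationally invariant models, it has been improved to a power of $n$ (Basu, Sidoravicius and Sly (2026); Armstrong and Bou-Rabee (2026)). By (1.6), it is exact for the flows considered here. The cutset chooses the best of about $m$ heights, and the costs of these heights are nearly Gaussian.
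\medskip

{\bf Remark 3.} We prove nothing for $d=3$, or for arbitrary $F$ in a fixed dimension. For $d=3$ the cutset is predicted to be rough (Huse and Henley (1985)), and the theorems are not expected to hold there.
\medskip

{\bf Remark 4.} The walls of section 2 are those of Dobrushin (1972). The method of section 4, which shifts the columns of the environment and compares coarser and coarser shifts, is due to Bassan, Gilboa and Peled (2023). It builds on Fisher, Fr\"ohlich and Spencer (1984) and Ding and Zhuang (2024); see also Bovier and K\"ulske (1994). The count under (B) is in the spirit of Lebowitz and Mazel (1998) and Balister and Bollob\'as (2007). The contours of Lemma 3 allow us to treat free sides, atoms and zero capacities. The limit laws then come from an exact expansion of the minimum cut over rectangles, given in section 5. A related central limit theorem, for the random field Ising model, is in Chatterjee (2019).

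\section{A construction for flattening a cutset.}

Write $D=d-1$ and $N=n^D$. We always take $n$ large. Points of $\Lambda$ are called {\em sites}, and $x\sim x'$ means that two sites are neighbors. For $A\subset\Lambda\times\ZZ$, let $A_x=\{y:(x,y)\in A\}$, and let $\partial A$ be the set of edges of the cylinder $\Lambda\times\ZZ$ with exactly one end in $A$. Put $\tau(A)=\sum_{e\in\partial A}\tau(e)$. We call $A$ {\em admissible} if it contains all sufficiently low vertices and no sufficiently high ones. Two edges are {\em adjacent} if they lie on a common unit square. A {\em surface} is an admissible set $A$ such that $\partial A$ is connected.

The unit squares generate the cycles of the cylinder. Hence a set of edges is a boundary exactly when it has an even number of edges on each unit square. If $A$ is admissible, each component of $\partial A$ is therefore a boundary. A vertical line crosses one of these components an odd number of times, and that component bounds a surface. It follows that optimal cutsets are boundaries of surfaces, and
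\[
\phi(n,m)=\min\{\tau(A): A\text{ is a surface},\ \Lambda\times(-\infty,0]\subset A\subset\Lambda\times(-\infty,m-1]\}. \tag{2.1}
\]

Let $A$ be admissible, and let $v_x$ be the number of vertical edges of $\partial A$ over $x$. The {\em height} and the {\em weight} at $x$ are
\[
h_x=|A_x\cap[1,\infty)|-|(-\infty,0]\setminus A_x|,\qquad w_x=v_x-1+\frac12\sum_{x'\sim x}|A_x\triangle A_{x'}|.
\]
The height $h_x$ lies between the lowest and the highest endpoints of the vertical edges of $\partial A$ over $x$. We write $w(\Gamma)=\sum_{x\in\Gamma}w_x$. A site is {\em regular} if $w_x=0$; otherwise $w_x\geq1/2$. A {\em wall} is a connected component of the set of irregular sites.

A set $\Gamma\subset\Lambda$ is {\em saturated} if it contains every wall that it meets. In that case,
\[
A_x=A_{x'}\text{ is a half-line whenever } x\in\Gamma,\ x'\notin\Gamma\text{ and } x\sim x', \tag{2.2}
\]
since one of the two sites is regular. The set $S(\Gamma)$ of edges of $\partial A$ over $\Gamma$ then has $|\Gamma|+w(\Gamma)$ elements.

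\medskip
{\bf Lemma 1.} {\em An admissible set is a surface if and only if $S(W)$ is connected for every wall $W$. For a surface, $S(\Gamma)$ is connected for every connected saturated $\Gamma$.}
\medskip

{\bf Proof.} Equal half-lines over neighboring sites have adjacent boundary edges. So if all the $S(W)$ are connected, then so is $S(\Gamma)$ for every connected saturated $\Gamma$, including $\Lambda$.

Conversely, let $A$ be a surface and let $W\neq\Lambda$ be a wall. Call the single vertical edge over a site of $W$ that has a neighbor outside $W$ a {\em rim edge}. Let $S_1$ be a component of $S(W)$. For neighbors $x,x'\in W$, each vertical square between them has an even number of edges of $S_1$. Summing over these squares, we see that the number of vertical edges of $S_1$ over $x$ has the same parity for all $x\in W$. Thus one component contains all the rim edges.

Two edges of $\partial A$ on a horizontal square lie over the same wall. Together with (2.2), this shows that only rim edges can be adjacent to $\partial A\setminus S(W)$. Since $\partial A$ is connected, $S(W)$ has no other component. $\Box$

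\medskip
{\bf Lemma 2.} {\em For each wall $W$ of a surface there is a set $J_W\subset S(W)$ with $|J_W|\leq3w(W)/D$ such that every edge of $S(W)$ is within three steps of $J_W$. In particular, $w(W)\geq D/3$.}
\medskip

{\bf Proof.} Call an edge of $S(W)$ {\em rich} if it is adjacent to at least $D-1$ edges of $S(W)$. A horizontal edge is rich, since it lies on at least $D-1$ horizontal squares. A vertical edge over a site with $v_x>1$ is rich, since all the neighbors of that site are in $W$.

Suppose that $x\in W$ and $v_x=1$. Choose $x'\sim x$ with $A_{x'}\neq A_x$. The square between $x$ and $x'$ that contains the vertical edge over $x$ has a second edge of $\partial A$. Either this edge is horizontal, or it is vertical and $v_{x'}>1$. So every edge is within one step of a rich edge.

Let $J_W$ be a maximal set of rich edges at mutual distance at least three in $S(W)$. Their closed neighborhoods are disjoint, and $|S(W)|\leq3w(W)$. $\Box$
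\medskip

Let $\Gamma$ be saturated. Around a unit square of $\Lambda$, all the non-zero increments of $h$ occur in one wall. Hence there is a function $\theta:\Lambda\to\ZZ$, unique up to a constant, such that for $x\sim x'$,
\[
\theta_x-\theta_{x'}=(h_x-h_{x'})\,1\{x,x'\in\Gamma\}.
\]
We call $\theta$ a {\em potential} of $\Gamma$. Since $|h_x-h_{x'}|\leq|A_x\triangle A_{x'}|$, its variation satisfies
\[
\sum_{\{x,x'\}:\,x\sim x'}|\theta_x-\theta_{x'}|\leq w(\Gamma). \tag{2.3}
\]
We {\em flatten} a surface $A$ on $\Gamma$ by setting
\[
A'_x=A_x-\theta_x\ \text{ for } x\notin\Gamma,\qquad A'_x=(-\infty,h_x-\theta_x]\ \text{ for } x\in\Gamma. \tag{2.4}
\]
The height of $A'$ is $h-\theta$. By (2.2), the walls in $\Gamma$ disappear, and each other $S(W)$ is translated vertically. By Lemma 1, $A'$ is a surface.

A connected set of sites is {\em short} if its $\ell^\infty$ diameter is at most $n/3$. The complement in $\Lambda$ of its bounding box is then connected and meets every coordinate line. For a short wall $W$, let $\theta^W$ be the potential that vanishes off the bounding box. By (2.3),
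\[
\|\theta^W\|_\infty\leq w(W),\qquad \|\theta^W\|_1\leq n\,w(W).
\]
If all walls are short, then $h-\sum_W\theta^W$ is a constant, which we call the {\em level} of $A$. For a rectangle $Q\subset\Lambda$, let ${\cal C}_k(Q)$ be the class of surfaces whose walls are all short and contained in $Q$, and whose level is $k$.

Suppose that $A\in{\cal C}_k(\Lambda)$ and that all its walls have weight at most $u\geq1$. Each wall has at most $2u$ sites, so a site lies in at most $(4u)^D$ bounding boxes. Hence $|h_x-k|\leq u(4u)^D$. Each $S(W)$ is connected and has at most $3u$ edges. Therefore,
\[
\partial A\text{ lies in }\Lambda\times[k-(5u)^d,\ k+(5u)^d]. \tag{2.5}
\]

We need a Poincar\'e inequality with a constant free of the dimension. Let $R$ be a rectangle with at most $a$ sites per side, and let $\theta_R$ be the smallest median of $\theta$ on $R$. Then
\[
\sum_{x\in R}|\theta_x-\theta_R|\leq\frac a2\sum_{\{x,x'\}\subset R:\,x\sim x'}|\theta_x-\theta_{x'}|. \tag{2.6}
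\]
Indeed, the left side is at most $|R|\,\EE|\theta_X-\theta_{X'}|$, where $X$ and $X'$ are independent and uniform on $R$. Change $X$ into $X'$ one coordinate at a time. A given edge of a line lies between two independent uniform points of that line with probability at most $1/2$, and (2.6) follows.

A {\em penalty} is a non-random function $V$ from surfaces to $[0,\infty]$ with two properties. It vanishes on some surface without walls. If $V(A)<\infty$ and $\Gamma$ is saturated, then the potential can be chosen so that
\[
\|\theta\|_1\leq n\,w(\Gamma),\qquad V(A')\leq V(A)+w(\Gamma)/8. \tag{2.7}
\]
We use two penalties. The first is $0$ on ${\cal C}_k(Q)$ and $\infty$ elsewhere; for it, take $\theta=\sum_{W\subset\Gamma}\theta^W$. The second is
\[
V_m(A)=\frac N{8n}\dist(\bar h,[0,m]),\qquad \bar h=\frac1N\sum_xh_x. \tag{2.8}
\]
For it, take $\theta$ with $\theta_\Lambda=0$ and use (2.6).

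\section{Counting contours.}

We use two parameters. Under (A), $r_0\geq2$ is a large power of two that depends on $b$ and $d$, and $K=1/(8(2r_0)^D)$. Under (B), $r_0=1$ and $K=\sqrt D$.

For each power of two $r\leq n$, cut $\{1,\dots,n\}$ after the multiples of $r$ that are at most $n-r$. The products of the resulting intervals are the {\em $r$-blocks}. Their sides have between $r$ and $2r-1$ sites, and the partitions are nested. At the largest scale, denoted by $r_*$, the only block is $\Lambda$.

Let $\rho(\Gamma)$ be the number of regular sites in $\Gamma$. A {\em contour} of a surface is a non-empty connected union $\Gamma$ of $r_0$-blocks with $w(\Gamma)\geq K\rho(\Gamma)$. Thus
\[
|\Gamma|\leq(2+1/K)\,w(\Gamma). \tag{3.1}
\]
The $r_0$-blocks that meet a given wall form a contour.

\medskip
{\bf Lemma 3.} {\em Every contour is contained in a saturated contour $\Gamma$ with the following property. If $U\cup\Gamma$ is a connected union of $r_0$-blocks, and each site of $U\setminus\Gamma$ has at least $D$ neighbors in $U$, then}
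\[
w(U\setminus\Gamma)\leq|U|. \tag{3.2}
\]

{\bf Proof.} Let $\Gamma$ maximize $w-K\rho$ among the connected unions of $r_0$-blocks that contain the given contour. Adding a neighboring block with an irregular site would increase $w-K\rho$. So $\Gamma$ is a saturated contour. Under (A), comparison with $U\cup\Gamma$ gives (3.2), since $K\leq1$.

Under (B), let $J$ be a maximal subset of $U\setminus\Gamma$ with mutual $\ell^1$ distances at least three. Then $|J|\leq|U|/D$, and $J\cup\Gamma$ is connected by jumps of length at most five. So we can add at most $5|J|$ sites to $\Gamma$ to get a connected set that contains $J$. Let $w^*$ be the total weight of the walls that meet $U\setminus\Gamma$. They are disjoint from $\Gamma$, and by Lemma 2 there are at most $3w^*/D$ of them. Each can be attached by adding at most one more site. Maximality gives
\[
w^*\leq K(5|U|+3w^*)/D.
\]
Hence $w^*\leq|U|$ when $D\geq64$. $\Box$
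\medskip

A contour as in Lemma 3 is called {\em full}. Fix $x_0\in\Lambda$, $y_0\in\ZZ$ and an integer $t\geq1$. Consider a surface with $h_{x_0}=y_0$, a full contour $\Gamma\ni x_0$ of weight $t$, and a potential $\theta$ of $\Gamma$ with $\|\theta\|_1\leq nt$. We call the pair $(S(\Gamma),\theta)$ a {\em pattern}.

For $r_0\leq r\leq r_*$, let $\theta^{(r)}$ equal $\theta_R$ on each $r$-block $R$. Put $\theta^{(2r_*)}=0$ and
\[
B_r=\{x:\theta^{(r)}_x\neq\theta^{(2r)}_x\},\qquad \Theta_r=(\theta^{(r)},\theta^{(2r)},\dots,\theta^{(2r_*)}).
\]
Note that $\theta^{(r_0)}=\theta$ off $\Gamma$. By (2.3) and (2.6), $\|\theta-\theta^{(r)}\|_1\leq rt$. This also holds for $r=2r_*$, since $n<2r_*$. Let $w'$ be the weight of the flattened surface $A'$. We claim that
\[
|B_r|\leq\|\theta^{(r)}-\theta^{(2r)}\|_1\leq3rt,\qquad w'(B_r)\leq3rt. \tag{3.3}
\]

Only the last inequality needs an argument. For $r\leq r_*$, let $U_r=\{\theta\neq\theta^{(r)}\}$, and suppose that $x\in U_r\setminus\Gamma$. Then $r\geq2$, and $\theta$ has the same value at $x$ and at its neighbors. So the neighbors of $x$ in its $r$-block are in $U_r$, and there are at least $D$ of them. Also, a path in that block from $x$ to a site where $\theta$ equals the median stays in $U_r$ until it reaches $\Gamma$. Finally, $U_r\setminus\Gamma$ is a union of $r_0$-blocks. Thus (3.2) gives $w'(U_r)\leq|U_r|\leq rt$. For $r<r_*$, we use $B_r\subset U_r\cup U_{2r}$. The set $B_{r_*}$ is empty or equal to $\Lambda$, and in the second case we use (3.2) with $U=\Lambda$. This proves (3.3).

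Since $B_r$ is a union of $r$-blocks,
\[
B_r\neq\emptyset\quad\text{implies}\quad r^{D-1}\leq3t. \tag{3.4}
\]

{\bf Lemma 4.} {\em For $r\geq\max\{r_0,2\}$, the patterns give at most $\exp(LD^2t\,r^{1-D}\log r)$ different sequences $\Theta_r$.}
\medskip

{\bf Proof.} By (3.3), $\theta^{(r)}-\theta^{(2r)}$ is a sum of at most $q=3t\,r^{1-D}$ functions $\pm1_R$, where $R$ is an $r$-block in its support. If $q<1$, there is one possibility, so let $q\geq1$. Each such $R$ is $\Lambda$ or lies in a $2r$-block that meets $\Gamma$. Index the $r$-blocks by points of $\ZZ^D$. Then $R$ is within $\ell^1$ distance $2D$ of an $r$-block that meets $\Gamma$.

A walk from $x_0$ with at most $2|\Gamma|$ steps visits all of $\Gamma$. List the blocks $R$ in the order given by this walk. The successive differences of their indices, starting from the block of $x_0$, form an integer vector with at most $Dq$ entries. Its $\ell^1$ norm is at most $M=2|\Gamma|+4Dq$. The number of vectors in $\ZZ^j$ with norm at most $M$ is bounded by $(2e(1+M/j))^j$, which increases with $j$. By (3.1) and $1/K\leq r^{3D}$, the number of possible differences $\theta^{(r)}-\theta^{(2r)}$ is at most
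\[
4^q\big(2e(1+M/(Dq))\big)^{Dq}\leq\exp(LD^2q\log r).
\]
Multiply these bounds over the scales $r,2r,\dots,r_*$. $\Box$

\medskip
{\bf Lemma 5.} {\em The number of patterns is at most $e^{C_1t}$ under (A), where $C_1=C_1(d,r_0)$. It is at most $C\exp(Lt\,D^{-1/2}\log D)$ under (B).}
\medskip

{\bf Proof.} The set $S(\Gamma)$ determines $\Gamma$, the sets $A_x$ for $x\in\Gamma$, and hence $\theta$ up to a constant. By (2.3) and $\|\theta\|_1\leq nt$, we have $\|\theta\|_\infty\leq2t$. So there are at most $5t$ choices for the constant.

By Lemma 1, $S(\Gamma)$ is connected. It has at most $Ct$ edges, and one of them lies over $x_0$ within distance $Ct$ of the height $y_0$; here $C$ depends only on $K$. In a graph with degrees at most $\Delta$, at most $(e\Delta)^j$ connected sets of size $j$ contain a given point. This proves the bound under (A).

Under (B), we encode $S(\Gamma)$ by a few of its edges. Choose a corner of $\Lambda$ and an order of the coordinates. Join each site to the corner by changing its coordinates in that order. This gives a spanning tree of $\Lambda$. An edge in the $j$-th direction belongs to the tree only if its first $j-1$ coordinates agree with those of the corner. For a uniformly random choice, a given edge therefore belongs to the tree with probability at most $2/D$. So one of these $2^DD!$ trees has at most $2t/D$ horizontal edges of $S(\Gamma)$ over it.

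Next choose $x_1\in\Gamma$ with $v_{x_1}\leq1+t/N$. This is possible by (2.2) if $\Gamma\neq\Lambda$, and by averaging if $\Gamma=\Lambda$. Mark the following edges of $S(\Gamma)$, with a different label for each kind:
\begin{itemize}
\item[(i)] the horizontal edges over the tree;
\item[(ii)] the vertical edges over $x_1$;
\item[(iii)] the edges over the regular sites of $\Gamma$;
\item[(iv)] the edges of $J_W$, for the walls $W\subset\Gamma$.
\end{itemize}
Since $t\geq D/3$ and $\rho(\Gamma)\leq t/\sqrt D$, there are at most $Lt/\sqrt D$ marks.

The tree and the marks determine $S(\Gamma)$. To see this, let $y$ be the constant value of $h-\theta$ on $\Gamma$. Put $A^*_x=A_x$ on $\Gamma$, and $A^*_x=(-\infty,\theta_x+y]$ off $\Gamma$. The horizontal edges of $\partial A^*$ are exactly those of $S(\Gamma)$. So (ii) gives $A^*_{x_1}$, and (i) gives all the other sets $A^*_x$ along the tree. The irregular sites of $A^*$, together with (iii), give $\Gamma$.

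Every edge of $S(\Gamma)$ is within three steps of a marked edge. Hence the marked edges are connected in the graph that joins edges at most seven steps apart. This graph has degrees at most $LD^7$. There are at most $Ct$ choices for a marked edge near $x_0$, and the count of connected sets gives the result. $\Box$

\section{Probability estimates and proof of Theorem 1.}

{\bf Lemma 6.} {\em Let $f(\tau)=\inf_i\big(a_i+\sum_{e\in S_i}\tau(e)\big)$, for a countable non-empty family with $a_i\geq0$ and $|S_i|\leq M$. Let $X$ and $Y$ have the law of $f(\tau)$, with any joint distribution. Then for $0\leq u\leq M$,}
\[
\PP[Y-X>u]\leq\exp\big(-u^2/(Lb^2M)\big).
\]

{\bf Proof.} Suppose first that the family is finite. Let $f_e$ be the value of $f$ when $\tau(e)$ is replaced by an independent copy $\tau'(e)$. Theorem 6.15 of Boucheron, Lugosi and Massart (2013) states that, with $\chi(x)=x(e^x-1)$ and real $\lambda$,
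\[
\lambda\EE[fe^{\lambda f}]-\EE e^{\lambda f}\log\EE e^{\lambda f}\leq\sum_e\EE\big[e^{\lambda f}\chi(\lambda(f_e-f)_+)\big].
\]
Now $(f_e-f)_+$ vanishes off a minimizing set $S_i$, and is at most $\tau'(e)$ on it. By (1.1), the right side is at most $Lb^2M\lambda^2\EE e^{\lambda f}$ for $|\lambda|\leq1/(2b)$. Divide by $\lambda^2\EE e^{\lambda f}$ and integrate. This gives
\[
\EE e^{\lambda(f-\EE f)}\leq\exp(Lb^2M\lambda^2)\quad\text{for } |\lambda|\leq1/(2b).
\]
The Cauchy--Schwarz and Markov inequalities prove the lemma for finite families. The last display passes to a countable family by monotone limits. $\Box$
\medskip

The next lemma is the main estimate.

\medskip
{\bf Lemma 7.} {\em Let $V$ be a penalty and let $G=\inf_A(\tau(A)+V(A))$. Fix $x_0\in\Lambda$, $y_0\in\ZZ$ and $s\geq1$. With probability at least $1-C\exp(-cs^{1/4})$, no surface with $h_{x_0}=y_0$ and
\[
\tau(A)+V(A)\leq G+s/8
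\]
has a contour through $x_0$ of weight at least $s$. The constants do not depend on $V$ or $n$.}
\medskip

{\bf Proof.} By Lemma 3, we may take the contour $\Gamma$ to be full, with an integer weight $t\geq s$. Choose $\theta$ as in (2.7). It is enough to bound the probability by $C\exp(-ct^{1/4})$ for each fixed $t$.

Assign the edge from $(x,y)$ in a positive coordinate direction to the site $x$. For $\xi:\Lambda\to\ZZ$, let $\tau^\xi$ give this edge the capacity of its vertical translate by $\xi_x$. For non-random $\xi$, the environment $\tau^\xi$ has the same law as $\tau$. Write $\tau_r=\tau^{\theta^{(r)}}$.

Since $\theta^{(r_0)}=\theta$ off $\Gamma$, (2.4) gives
\[
\tau(A)-\tau_{r_0}(A')=\sum_{e\in S(\Gamma)}\tau(e)-\sum_{x\in\Gamma}\tau(e_x), \tag{4.1}
\]
where $e_x$ is a vertical edge over $x$ determined by the pattern. For a fixed pattern, the right side has mean $t$. After cancellations, it is a sum of at most $(5+2/K)t$ independent terms $\pm\tau(e)$.

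Under (B), Bernstein's inequality shows that this sum is below $t/2$ with probability at most $\exp(-t/(Lb^2))$. Under (A), that probability is at most
\[
e^{-\lambda t/2}\big(\EE e^{\lambda|\tau(e)-1|}\big)^{(5+2/K)t}\leq e^{-\lambda t/2}(1+\epsilon_0e^{\lambda b})^{(5+2/K)t}.
\]
Take $\lambda=2C_1+4$, and then $\epsilon_0$ so small that this is at most $e^{-(C_1+1)t}$. In both cases we can sum over the patterns by Lemma 5. Under (B) we use $b^2\leq d^{2/5}$ and take $d_0$ large. Outside an event of probability $Ce^{-ct}$, the quantity (4.1) is therefore at least $t/2$. By (2.7), this gives
\[
\tau_{r_0}(A')+V(A')\leq G-t/4. \tag{4.2}
\]

We now undo the shift one scale at a time. Let ${\cal A}_r$ be the class of surfaces whose weight on $B_{r'}$ is at most $3r't$ for all scales $r'$ with $r\leq r'\leq r_*$. This class depends only on $\Theta_r$ and $t$. Put
\[
X_r=\inf_{{\cal A}_r}(\tau_r+V),\qquad Y_r=\inf_{{\cal A}_r}(\tau_{2r}+V).
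\]
By (3.3), $A'\in{\cal A}_{r_0}$, so (4.2) gives $X_{r_0}\leq G-t/4$. Also, $Y_r\geq X_{2r}$ and $X_{2r_*}=G$. Hence $\sum_r(Y_r-X_r)\geq t/4$. Since $\sum_rr^{-1/4}<7$, there is a scale $r$ with
\[
Y_r-X_r>t\,r^{-1/4}/28. \tag{4.3}
\]
Then $B_r\neq\emptyset$, so $r\leq\sqrt{3t}$ by (3.4).

Fix $r$ and a possible value of $\Theta_r$. Condition on the capacities assigned to the sites outside $B_r$. The environments $\tau_r$ and $\tau_{2r}$ agree there, and each of them is an independent sample from $F$ over $B_r$. Thus $X_r$ and $Y_r$ have the same conditional law. By (3.3), a surface in ${\cal A}_r$ has at most $|B_r|+6rt\leq9rt$ edges assigned to $B_r$. Lemma 6 bounds the probability of (4.3) by
\[
\exp\big(-t/(Lb^2r^{3/2})\big). \tag{4.4}
\]

We compare (4.4) with the number of sequences $\Theta_r$. For $r\geq\max\{r_0,2\}$, the ratio of the exponent in Lemma 4 to the one in (4.4) is
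\[
Lb^2D^2r^{5/2-D}\log r.
\]
Under (A) we have $D\geq3$, so this ratio is below $1/2$ when $r_0=r_0(b,d)$ is large. This choice of $r_0$ comes before the choice of $\epsilon_0$. Under (B) the ratio is below $1/2$ for all $r\geq2$ when $d_0$ is large. For $r=1$ under (B), we use Lemma 5 instead.

So (4.3) holds for some $\Theta_r$ with probability at most $C\exp(-ct\,r^{-3/2})$. Summing over $r\leq\sqrt{3t}$ proves the lemma. $\Box$
\medskip

Let ${\cal G}_k(Q,s)$ be the event that no $A\in{\cal C}_k(Q)$ with $\tau(A)\leq\inf_{{\cal C}_k(Q)}\tau+s/8$ has a contour of weight at least $s$. On this event, all these surfaces satisfy (2.5) with $u=s$. In particular, the infimum is attained.

\medskip
{\bf Lemma 8.} {\em For $s\geq1$, $\ \PP[{\cal G}_k(Q,s)]\geq1-C|Q|\exp(-cs^{1/4})$.}
\medskip

{\bf Proof.} Suppose that $A$ violates the event, and take one of its contours with the largest weight $u\geq s$. By Lemma 3, $u$ is an integer. Every wall lies in a contour, so its weight is at most $u$. The chosen contour contains an irregular site $x_0$, which lies in $Q$. By (2.5), $|h_{x_0}-k|\leq(5u)^d$. Apply Lemma 7 with $u$ in place of $s$, and sum over $x_0$, $h_{x_0}$ and $u$. $\Box$
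\medskip

A surface in ${\cal C}_k(Q)$ equals $(-\infty,k]$ over $\Lambda\setminus Q$ and over the neighbors of that set. Define
\[
T_k(Q)=\inf_{A\in{\cal C}_k(Q)}\ \sum_{e\in S(Q)}\tau(e),\qquad T_k(\emptyset)=0.
\]
This variable depends only on the edges with both ends over $Q$. It is at most the capacity of the flat cut over $Q$ at height $k$.

\medskip
{\bf Proof of Theorem 1.} Place $\Lambda$ at the center of a cube of side $3n$, and use that cube as the base of the cylinder. Extend a pinned cutset by the flat cut outside $\Lambda$. The argument for (2.1) shows that
\[
\psi(n)=T_0(\Lambda)\quad\text{in the larger cube}, \tag{4.5}
\]
and that optimal pinned cutsets come from minimizers in ${\cal C}_0(\Lambda)$. Apply Lemma 8 and (2.5) with $s=h^{1/d}/5$. For $s<1$ the bound is trivial. $\Box$

\section{Patching cutsets.}

We first show that the walls of two surfaces cannot together form a long chain.

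\medskip
{\bf Lemma 9.} {\em Suppose that neither $A$ nor $\tilde A$ has a contour of weight at least $s$. Then each component $\Sigma$ of the union of their irregular sets has fewer than $4s$ sites.}
\medskip

{\bf Proof.} By symmetry, assume that $u=w(\Sigma)\geq\tilde w(\Sigma)$. Then $|\Sigma|\leq4u$. It is enough to find a contour of $A$ that contains all the walls of $A$ in $\Sigma$, for then $u<s$. Under (A), take the $r_0$-blocks that meet $\Sigma$.

Under (B), take the sets $J_W$ for the walls of both surfaces in $\Sigma$, and let $J$ be the set of sites to which their edges are assigned. Then $|J|\leq6u/D$, and each site of $\Sigma$ is within distance six of $J$. So $J$ is connected by jumps of length at most $13$, and it lies in a connected set of at most $78u/D$ sites. This set meets every wall of $A$ in $\Sigma$. Its union with these walls is a contour once $78K\leq D$. $\Box$
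\medskip

Let a rectangle $Q$ have $l$ sites on its side in some direction. Let $Q^-$, $Q^+$ and $Q^\pm$ be obtained by removing the first face, the last face, or both faces in that direction.

\medskip
{\bf Lemma 10.} {\em Let $l\geq12$. If ${\cal G}_k(\cdot,l/12)$ occurs for these four rectangles, then}
\[
T_k(Q)+T_k(Q^\pm)=T_k(Q^-)+T_k(Q^+). \tag{5.1}
\]

{\bf Proof.} Let $A$ and $\tilde A$ be minimizers for the two rectangles on one side of (5.1). By Lemma 9, each component $\Sigma$ of the union of their irregular sets has fewer than $l/3$ sites, so it is short. Let ${\rm ext}(\Sigma)$ be the component of $\Lambda\setminus\Sigma$ that contains the complement of the bounding box of $\Sigma$. For each wall $W\subset\Sigma$, the potential $\theta^W$ vanishes on ${\rm ext}(\Sigma)$.

Let $U$ be the union of the sets $\Lambda\setminus{\rm ext}(\Sigma)$, over the components that meet the first face of $Q$. Then $U$ misses the last face. Take neighbors $x\in U$ and $x'\notin U$. The site $x$ belongs to a component $\Sigma$ that meets the first face, and $x'$ is regular for both surfaces.

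We claim that $x'\in{\rm ext}(\Sigma')$ for every component $\Sigma'$. If $\Sigma'$ meets the first face, this follows from $x'\notin U$. Otherwise, the bounding box of $\Sigma'$ misses the first face. The set $\Sigma\cup\{x'\}$ is connected, avoids $\Sigma'$ and meets that face, which proves the claim. So all the potentials vanish at $x'$, and both surfaces equal $(-\infty,k]$ over $x$ and $x'$.

Exchange the parts of $A$ and $\tilde A$ over $U$. This preserves the total capacity, and each wall passes unchanged to one of the two new sets. By Lemma 1 and the claim, they are surfaces of level $k$. The walls that meet the first face have been exchanged, and those that meet the last face have not. So the new surfaces belong to the two classes on the other side of (5.1). This proves both inequalities. The flat parts outside the rectangles contribute equally to the two sides. $\Box$
\medskip

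For a set $I$ of the $2D$ faces of $Q$, let $Q^I$ be what remains after these faces are removed. Define
\[
g_k(Q)=\sum_I(-1)^{|I|}T_k(Q^I).
\]
Summing in one coordinate at a time gives the exact expansion
\[
T_k(Q)=\sum_{Q'\subset Q}g_k(Q'), \tag{5.2}
\]
where $Q'$ runs over the non-empty rectangles. Let $l(Q)$ be the number of sites on the longest side of $Q$.

\medskip
{\bf Lemma 11.} {\em Uniformly in $n$, $k$ and $Q$,}
\[
\PP[g_k(Q)\neq0]+\|g_k(Q)\|_2\leq C\exp(-c\,l(Q)^{1/4}).
\]

{\bf Proof.} Group the terms of $g_k(Q)$ in fours, according to the two faces in the longest direction. By Lemmas 8 and 10, all the groups vanish outside an event of the stated probability. The bound on the norm follows from the Cauchy--Schwarz inequality, since $\|g_k(Q)\|_4\leq C|Q|$. $\Box$

\section{Proof of Theorem 2.}

We treat $\psi(n)$ together with the variables
\[
G_k=T_k(\Lambda),\qquad k\in\ZZ,
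\]
for which the base of the cylinder is $\Lambda$ itself. The sides are then free, and the sequence $(G_k)$ is stationary.

Suppose that $l(Q)\leq n/3$. Every wall in $Q$ is then short. So, up to translation, $g_k(Q)$ depends only on the side lengths $l_1,\dots,l_D$ of $Q$ and on which of its faces lie on $\partial\Lambda$. It does not otherwise depend on $n$. We call these data the {\em type} of $Q$. A type is {\em interior} if no face lies on $\partial\Lambda$. The number of rectangles of a given type is a product of factors $1$ and $n-l_i-1$. By (5.2) and Lemma 11, there is a polynomial $\mu$ of degree at most $D$ such that
\[
\EE G_k=\mu(n)+O(e^{-cn^{1/4}}). \tag{6.1}
\]
In (4.5), all rectangles are interior, and the number of each type is $\prod_i(n-l_i+1)$. This gives the polynomial $\tilde\mu$. In both polynomials, the coefficient of $n^D$ is the sum of $\EE g_0(Q)$ over the interior types. We identify it as $\nu$ in section 7.

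The variables $g_0(Q)$ and $g_k(Q')$ are independent when $Q\cap Q'=\emptyset$. Regarding all rectangles of $\ZZ^D$ as interior, put
\[
\gamma(k)=\sum_{Q\text{ with lowest corner }0}\ \sum_{Q'}\Cov(g_0(Q),g_k(Q')),\qquad\sigma^2=\gamma(0).
\]
By Lemma 11, the series converges absolutely, and uniformly in $k$,
\[
\Cov(G_0,G_k)=\gamma(k)N+O(n^{D-1}),\qquad\Var\psi(n)=\sigma^2N+O(n^{D-1}). \tag{6.2}
\]

{\bf Lemma 12.} {\em We have $\sigma>0$. There is $\kappa<1$ such that $0\leq\gamma(k)\leq\kappa\sigma^2$ for all $k\neq0$.}
\medskip

{\bf Proof.} Choose $\alpha<\beta\leq\beta'$ such that $[0,\alpha]$ and $[\beta,\beta']$ both have positive mass under $F$. We work in the setting of (4.5). Let $Q_x\subset\Lambda$ be the cube of radius $l$ around $x$, where $l$ is a large constant. Put $s=(\log l)^5$ and $s'=24\beta's$. Let $I_x$ be the set of vertical edges over $x$ within height $(5s')^d$ of zero. By Lemma 8, the event ${\cal G}_0(Q_x,s)\cap{\cal G}_0(Q_x,s')$ has probability at least $1/2$.

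On this event, a minimizer has at most $2s$ vertical edges over $x$. Replacing the capacities on $I_x$ by values in $[\beta,\beta']$ therefore raises $T_0(Q_x)$ by at most $2\beta's$. By (2.5), a surface that avoids $I_x$ exceeds the old minimum by more than $3\beta's$. So after the replacement, every nearly minimal surface uses $I_x$. Lowering the capacities on $I_x$ to values in $[0,\alpha]$ then reduces $T_0(Q_x)$ by at least $\beta-\alpha$. Off the event, this last change cannot increase $T_0(Q_x)$. Hence
\[
\Var\big(\EE[T_0(Q_x)\mid\tau(e),\,e\in I_x]\big)\geq c\,e^{-C|I_x|}\geq\exp\big(-C(\log l)^{5d}\big).
\]

Expand $\psi(n)-T_0(Q_x)$ by (5.2). The terms with $x\notin Q$ do not depend on $I_x$. The others have $l(Q)>l$, so their sum has $L^2$ norm at most $C\exp(-cl^{1/4})$. For a fixed large $l$, we conclude that the conditional expectation of $\psi(n)$ given the capacities on $I_x$ has variance at least $c$. The sets $I_x$ are disjoint, so these centered conditional expectations are orthogonal projections, as in Wehr and Aizenman (1990). Summing over $x$ gives $\Var\psi(n)\geq cN$. Thus $\sigma>0$.

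Each $G_k$ increases with the capacities, so $\gamma(k)\geq0$ by Harris's inequality. The vertical shift is mixing, so $\gamma(k)\to0$ as $|k|\to\infty$, by dominated convergence. If $\gamma(k)=\sigma^2$ for some $k\neq0$, then $\Var(G_0-G_k)=o(N)$. By stationarity and the triangle inequality, $\gamma(jk)=\sigma^2$ for all $j$, which is impossible. $\Box$
\medskip

We use two published results on cumulants. First, let a variable be the sum of $M$ terms bounded by $a$. Suppose that the terms have a dependency graph with degrees less than $\Delta_0$; that is, sets of terms not joined by an edge are independent. Then its $j$-th cumulant is at most
\[
2^{j-1}j^{j-2}M\Delta_0^{j-1}a^j \tag{6.3}
\]
in absolute value (F\'eray, M\'eliot and Nikeghbali (2016), chapter 9). Second, let $X$ have mean zero and variance one, with $j$-th cumulant at most $j!/\Delta^{j-2}$ in absolute value for all $j\geq3$. Then, as $\Delta\to\infty$,
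\[
\PP[\pm X\geq z]=(1+o(1))\Phi(-z)\quad\text{uniformly for } 0\leq z\leq o(\Delta^{1/3}), \tag{6.4}
\]
where $\Phi$ is the standard normal distribution function (Saulis and Statulevi\v cius (1991), Lemma 2.3).

\medskip
{\bf Lemma 13.} {\em Let $\log n\leq\lambda\leq2n^{1/200}$, and let $X$ be one of $\psi(n)$, $G_0$ and $G_0+G_k$. Uniformly in $k$ and $0\leq z\leq2\lambda$,}
\[
\PP\big[\pm(X-\EE X)\geq z\sqrt{\Var X}\big]=(1+o(1))\Phi(-z)+O(e^{-c\lambda^2}).
\]

{\bf Proof.} Put $s=\lambda^8$. In the expansion (5.2) of $X$, delete the terms with $l(Q)>s$, and replace by zero each remaining term that exceeds $s^d$ in absolute value. Call the result $\hat X$. By Lemma 11 and (1.1), both $\PP[X\neq\hat X]$ and $\|X-\hat X\|_2$ are $O(e^{-c\lambda^2})$. By (6.2) and Lemma 12, $\Var\hat X\geq cN$.

Apply (6.3) with $M\leq2Ns^D$, $\Delta_0\leq Cs^{2D}$ and $a=s^d$. After standardization, $\hat X$ satisfies the hypothesis of (6.4) with
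\[
\Delta=c\sqrt N\,s^{-12D}\geq cn^{D/50}.
\]
Since $\lambda^3=o(\Delta)$, the lemma follows. $\Box$
\medskip

Taking $z$ fixed gives the central limit theorem for $\psi(n)$. Together with the expansions of the mean and the variance above, this proves Theorem 2.

\section{Proof of Theorem 3.}

Put $\lambda=\log(mn)$, $s=\lambda^8$ and $H=(5s)^d$. By (1.4),
\[
\log\lambda=o(\log m),\qquad H=m^{o(1)}.
\]
We call an event {\em negligible} if its probability is $O(e^{-c\lambda^2})$. A union of $(mn)^C$ events with this uniform bound is again negligible.

We first reduce $\phi(n,m)$ to the variables $G_k$. Let $\tilde\phi=\inf_A(\tau(A)+V_m(A))$, with the penalty (2.8). By (2.1), $\tilde\phi\leq\phi(n,m)$.

\medskip
{\bf Lemma 14.} {\em Outside a negligible event, each minimizer for $\tilde\phi$ has its boundary in a slab of height $2H$, and}
\[
\min_{-2H\leq k\leq m+2H}G_k\leq\tilde\phi\leq\phi(n,m)\leq\min_{2H\leq k\leq m-2H}G_k. \tag{7.1}
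\]

{\bf Proof.} By (1.1) and Lemmas 8 and 13, we may assume that the flat cut at height zero has capacity at most $2N$. We may also assume that, for every $k$ within $24n+2H$ of $[0,m]$, the event ${\cal G}_k(\Lambda,s)$ occurs and
\[
|G_k-\mu(n)|\leq\lambda\sigma\sqrt N. \tag{7.2}
\]
For $2H\leq k\leq m-2H$, a minimizer for $G_k$ fits in the box by (2.5). This gives the last inequality in (7.1).

Let $A$ be a surface with $\tau(A)+V_m(A)\leq\tilde\phi+1$. Then $V_m(A)\leq3N$, so $\bar h$ is within $24n$ of $[0,m]$. Suppose that $A$ has a contour of weight at least $s$ through a site $x_0$. Enlarge it to a full contour $\Gamma$. By (3.2) with $U=\Lambda$,
\[
w(\Gamma)\geq w(\Lambda)-N\geq|h_{x_0}-\bar h|-N\geq\dist(h_{x_0},[0,m])-24n-N.
\]
Apply Lemma 7 with the larger of $s$ and this lower bound, and sum over $x_0$ and $h_{x_0}$. The resulting event is negligible.

Outside that event, every such $A$ has walls of weight less than $s$. These walls are short, so $A$ has a level $k$, and $\partial A$ is within $H$ of that level. In particular, the infimum $\tilde\phi$ is attained. For a minimizer,
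\[
\tilde\phi\geq G_k+\frac N{8n}\big(\dist(k,[0,m])-H\big)_+.
\]
Compare this with the last inequality in (7.1), and use (7.2). We get
\[
\dist(k,[0,m])\leq H+16n\lambda\sigma/\sqrt N\leq2H,
\]
since $D\geq3$. This proves the first inequality. $\Box$
\medskip

Let $G_k^*$ be the minimum of $\tau(A)$ over the surfaces in ${\cal C}_k(\Lambda)$ whose boundary is within $H$ of the height $k$. By Lemma 8, $G_k^*=G_k$ outside a negligible event. Put
\[
Z_k=\sqrt{2\log m}\,\Big(\frac{\mu(n)-G_k^*}{\sigma\sqrt N}-z_m\Big).
\]
This sequence is stationary. Its parts over sets of indices more than $2H$ apart are independent.

Let $p(u)=\PP[Z_0\geq u]$. We use Lemma 13, (6.1), (6.2) and $\Phi(-z)\sim e^{-z^2/2}/(z\sqrt{2\pi})$. They give, uniformly for $|u|\leq4\log\lambda$,
\[
\log(m\,p(u))=-u+o(1+|u|). \tag{7.3}
\]
For $k\neq0$, Lemma 12 gives $\Var(G_0+G_k)\leq(2+2\kappa+o(1))\sigma^2N$. So Lemma 13 for $G_0+G_k$ shows that, in the same range of $u$,
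\[
\PP[Z_0\geq u,\ Z_k\geq u]\leq m^{-2/(1+\kappa)+o(1)}. \tag{7.4}
\]

Let $I$ be an interval of at most $2m$ integers. The Poisson approximation of Arratia, Goldstein and Gordon (1989, Theorem 1) bounds the left side below by
\[
\sum_{k,k'\in I:\,|k-k'|\leq2H}p(u)^2+\sum_{k,k'\in I:\,0<|k-k'|\leq2H}\PP[Z_k\geq u,\ Z_{k'}\geq u].
\]
By (7.3), (7.4) and $\kappa<1$, it follows that, uniformly in $I$ and $|u|\leq4\log\lambda$,
\[
\Big|\PP\big[\max_{k\in I}Z_k<u\big]-e^{-|I|p(u)}\Big|\to0. \tag{7.5}
\]
Both intervals in (7.1) have $(1+o(1))m$ points. Hence $\PP[Z\leq u]\to\exp(-e^{-u})$.

There are only $O(H)$ indices in the first interval of (7.1) that are not in the second, and $Hp(u)\to0$ for each fixed $u$. So the two minima in (7.1) agree with probability tending to one. On that event, each optimal cutset bounds a minimizer for $\tilde\phi$. Lemma 14 then gives the statement about slabs.

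It remains to show that the moments converge. For $u\geq0$, a union bound over $k$ and Lemma 13 give
\[
\PP[Z>u]\leq Ce^{-u/2}+Ce^{-c\lambda^2}. \tag{7.6}
\]
Here the values of $u$ with $z_m+u/\sqrt{2\log m}>\lambda$ are covered by the second term.

For the other tail, let $36\leq j\leq\lambda^2$. Choose $j$ intervals in $[2H,m-2H]$, each with $\lfloor m/(2j)\rfloor$ points and more than $2H$ apart. By (7.3), each of them satisfies $|I|\,p(-2\log j)\geq2$ for large $n$. By (7.5) and independence,
\[
\PP[Z<-2\log j]\leq2^{-j}+Ce^{-c\lambda^2}.
\]
So (7.6) holds for $-Z$ as well. Since $\phi(n,m)$ lies between zero and the capacity of a flat cut, each moment of $Z$ is at most a power of $mn$. Together with the two tail bounds, this shows that all moments of $Z$ stay bounded. Therefore they converge.

The Gumbel law has variance $\pi^2/6$, which gives (1.6). Finally, (1.5) shows that $(\phi(n,m)-\mu(n))/N\to0$ in probability. By (1.2), the coefficient of $n^{d-1}$ in $\mu$, and hence in $\tilde\mu$, is $\nu$. This completes the proof of Theorem 3.

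\begin{center}{\bf References}\end{center}
\begingroup\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Armstrong, S., and Bou-Rabee, A. (2026). Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.

Arratia, R., Goldstein, L., and Gordon, L. (1989). Two moments suffice for Poisson approximations: the Chen--Stein method. {\em Ann. Probab.} {\bf 17} 9--25.

Balister, P., and Bollob\'as, B. (2007). Counting regions with bounded surface area. {\em Comm. Math. Phys.} {\bf 273} 305--315.

Bassan, M., Gilboa, S., and Peled, R. (2023). Non-constant ground configurations in the disordered ferromagnet. arXiv:2309.06437.

Basu, R., Sidoravicius, V., and Sly, A. (2026). Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier. arXiv:2604.01214.

Benjamini, I., Kalai, G., and Schramm, O. (2003). First passage percolation has sublinear distance variance. {\em Ann. Probab.} {\bf 31} 1970--1978.

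Boucheron, S., Lugosi, G., and Massart, P. (2013). {\em Concentration Inequalities}. Oxford University Press.

Bovier, A., and K\"ulske, C. (1994). A rigorous renormalization group method for interfaces in random media. {\em Rev. Math. Phys.} {\bf 6} 413--496.

Chatterjee, S. (2019). Central limit theorem for the free energy of the random field Ising model. {\em J. Stat. Phys.} {\bf 175} 185--202.

Dembin, B., and Garban, C. (2023). Superconcentration for minimal surfaces in first passage percolation and disordered Ising ferromagnets. arXiv:2301.11248.

Ding, J., and Zhuang, Z. (2024). Long range order for random field Ising and Potts models. {\em Comm. Pure Appl. Math.} {\bf 77} 37--51.

Dobrushin, R. L. (1972). Gibbs state describing coexistence of phases for a three-dimensional Ising model. {\em Theory Probab. Appl.} {\bf 17} 582--600.

F\'eray, V., M\'eliot, P.-L., and Nikeghbali, A. (2016). {\em Mod-$\phi$ Convergence: Normality Zones and Precise Deviations}. Springer.

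Fisher, D. S., Fr\"ohlich, J., and Spencer, T. (1984). The Ising model in a random magnetic field. {\em J. Stat. Phys.} {\bf 34} 863--870.

Grimmett, G., and Kesten, H. (1984). First-passage percolation, network flows and electrical resistances. {\em Z. Wahrsch. verw. Gebiete} {\bf 66} 335--366.

Huse, D. A., and Henley, C. L. (1985). Pinning and roughening of domain walls in Ising systems due to random impurities. {\em Phys. Rev. Lett.} {\bf 54} 2708--2711.

Kesten, H. (1987). Surfaces with minimal random weights and maximal flows: a higher dimensional version of first-passage percolation. {\em Illinois J. Math.} {\bf 31} 99--166.

Lebowitz, J. L., and Mazel, A. E. (1998). Improved Peierls argument for high-dimensional Ising models. {\em J. Stat. Phys.} {\bf 90} 1051--1059.

Rossignol, R., and Th\'eret, M. (2010). Lower large deviations and laws of large numbers for maximal flows through a box in first passage percolation. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 46} 1093--1131.

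Saulis, L., and Statulevi\v cius, V. (1991). {\em Limit Theorems for Large Deviations}. Kluwer.

Wehr, J., and Aizenman, M. (1990). Fluctuations of extensive functions of quenched random couplings. {\em J. Stat. Phys.} {\bf 60} 287--306.

Zhang, Y. (2018). Limit theorems for maximum flows on a lattice. {\em Probab. Theory Related Fields} {\bf 171} 149--202.

\endgroup
\end{document}
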